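\documentclass{amsart}
\usepackage{amssymb}

\newcounter{intro}
\newtheorem{theo}[intro]{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remarks}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ag}{\mathfrak{a}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\LL}{\Lambda^{(2)}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}

\title[Positive harmonic functions on Hitchin manifolds]
{Positive harmonic functions on Hitchin manifolds and other Anosov quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the minimal Martin boundary of a class of locally symmetric spaces of higher rank and infinite volume, which contains all quotients by Hitchin representations in $\PSL_n(\R)$. For these quotients it has infinite dimension as soon as $n\ge4$.
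\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a connected semisimple Lie group with finite centre and no compact factor. Let $X=G/K$ be its symmetric space, with base point $o$, and $\Gamma\subset G$ a torsion-free discrete subgroup. We look for the positive solutions on $\Gamma\backslash X$ of
\begin{equation}\label{eq}
\Delta u=(s^2-|\rho|^2)\,u,\qquad s\ge0,
\end{equation}
where $\Delta=\operatorname{div}\operatorname{grad}$ and $\rho$ is the half sum of the positive roots. Harmonic functions correspond to $s=|\rho|$. A positive solution is \emph{minimal} if the only positive solutions below it are its multiples. The minimal solutions with $u(o)=1$, with the topology of locally uniform convergence, form the \emph{minimal Martin boundary}. Every positive solution is in a unique way an integral of them.

This boundary has been described for $X$ itself \cite{Ka,GJT}, for convex cocompact hyperbolic manifolds (see \cite{Su}) and for arithmetic quotients \cite{JM}. In each case it is a geometric space of finite dimension. Anosov subgroups are the higher rank counterpart of convex cocompact groups, and for them the problem has, to our knowledge, remained open. We solve it under a transversality hypothesis that holds for Hitchin representations and for all Anosov subgroups of products of rank one groups.

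Write $G=KAN$, let $B=MAN$ be the minimal parabolic subgroup and $\cF=G/B$. Let $W$ be the Weyl group, $w_0$ its longest element and $\mu:G\to\bar\Ag^+$ the Cartan projection. The position $w(a,x)\in W$ of two flags is defined by $(a,x)\in G\cdot(B,w(a,x)B)$. They are \emph{transverse} if it equals $w_0$. The Iwasawa cocycle and the Poisson kernels are defined by
$$gk\in Ke^{\sigma(g,kB)}N,\qquad P_\psi(go,x)=e^{-\psi(\sigma(g^{-1},x))}\quad(\psi\in\Ag^*).$$
We put $\Psi_s=\{\rho+\lambda:\lambda\text{ dominant},\ |\lambda|=s\}$ and $w\psi=\psi\circ w^{-1}$. The critical exponent of $\sum_\gamma e^{-t\psi(\mu(\gamma))}$ is denoted by $\delta_\psi$.

From now on $\Gamma$ is non-elementary and Anosov with respect to $B$ \cite{La,GW}. It is then a hyperbolic group, and its boundary is identified with a compact set $\Lambda\subset\cF$ of pairwise transverse flags. Let $\LL$ be the space of pairs of distinct points of $\Lambda$. A \emph{frame} of $y=(a,b)\in\LL$ is a $g\in G$ such that $y=(gB,gw_0B)$. The formulas
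$$x_w(y)=gwB,\qquad \kappa_w(y)=\sigma(g,wB)-w^{-1}\sigma(g,B)$$
do not depend on the frame and define continuous maps. The $x_w(y)$ are the chambers of the apartment through $a$ and $b$. We set $\cF_w=x_w(\LL)$ and $\cA=\bigcup_w\cF_w$. Our hypothesis is a strong form of Labourie's hyperconvexity:
\begin{equation}\tag{H}
\text{if $a,b,c\in\Lambda$ are distinct, then $c$ is transverse to every $x_w(a,b)$.}
\end{equation}
For $\varphi\in\Ag^*$, we call \emph{$\varphi$-current} a nonzero Radon measure $m$ on $\LL$ such that
$$m(\gamma E)=\int_Ee^{-\varphi(\sigma(\gamma,a))}\,dm(a,b)\qquad(\gamma\in\Gamma,\ E\text{ Borel}).$$
For $\varphi=0$ these are the oriented geodesic currents of \cite{Bo}.

\begin{theo}\label{class}
Assume {\rm(H)}. The minimal solutions of \eqref{eq} on $\Gamma\backslash X$ are exactly the positive multiples of the following functions, where $\psi$ ranges over $\Psi_s$.
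\begin{enumerate}
\item For $\delta_\psi=1$: the integral of $P_\psi(z,\cdot)$ against the Patterson--Sullivan measure of $\psi$ on $\Lambda$.
\item For $\delta_\psi<1$: the Eisenstein series $\sum_\gamma P_\psi(\gamma z,x)$, where $x\in\cF\setminus\cA$ satisfies
\begin{equation}\label{ray}
\sum_{p\in[1,a)}e^{(w(a,x)\psi)(\mu(p))}<\infty
\end{equation}
for each of the finitely many $a\in\Lambda$ not transverse to $x$. Here $[1,a)$ is a geodesic ray in the Cayley graph of $\Gamma$.
\item For $\delta_\psi<1$: the integrals
$$\int_{\LL}P_\psi(z,x_w(y))\,e^{-\psi(\kappa_w(y))}\,dm(y),$$
where $w\ne1,w_0$ and $m$ is an ergodic $w\psi$-current. These always converge.
\end{enumerate}
\end{theo}

The functions in i) come from the theory of conformal measures on the limit set, due to J.-F. Quint \cite{Q} and developed for Anosov groups in \cite{Sa,LO,CZZ}. For Zariski dense $\Gamma$, M. Lee and H. Oh \cite{LO} proved that $\cF$ carries no other $\psi$-conformal measure when $\delta_\psi=1$. S. Edwards and H. Oh \cite{EO} related positive joint eigenfunctions to conformal measures and gave existence results. What is new in Theorem \ref{class} is the range $\delta_\psi<1$, the only one that occurs for Hitchin representations in $\PSL_n(\R)$, $n\ge3$.

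The family iii) has no analogue in rank one. Its size depends on the limit cone $\cL\subset\Ag$, that is, the asymptotic cone of $\mu(\Gamma)$, which is convex. Recall from \cite{LOS} that, up to affine homeomorphism, there is exactly one metrizable Choquet simplex with more than one point whose extreme points are dense. This is the \emph{Poulsen simplex}, and its set of extreme points is homeomorphic to $\ell^2$.

\begin{theo}\label{poulsen}
Assume {\rm(H)}. Let $\psi\in\Psi_s$ with $\delta_\psi<1$, and let $w\neq1,w_0$.
\begin{enumerate}
\item There are functions of type {\rm iii)} attached to $(\psi,w)$ if and only if $w\psi$ vanishes at a nonzero point of $\cL$.
\item If $w\psi$ vanishes at a point of the relative interior of $\cL$, these functions, normalized at $o$, are the extreme points of a Poulsen simplex. The minimal Martin boundary then contains a copy of $\ell^2$.
\end{enumerate}
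\end{theo}

We show in Section \ref{appl} that ii) applies to harmonic functions for \emph{every} Hitchin representation in $\PSL_n(\R)$, $n\ge4$, and that for $n=3$ there is a sharp threshold. These quotients have geometric compactifications of finite dimension, such as that of M. Kapovich and B. Leeb \cite{KL}. For $n\ge 4$, none of them can be the Martin compactification.

The proofs rest on two facts. First, by rescaling at conical limit points as in \cite{KLP}, we show that every orbit in $\cF$ accumulates only on $\cA$. Second, currents can be approximated by gluing geodesic segments. For invariant measures this method is due to K. Sigmund \cite{Si}; here the segments carry exponential weights, which have to be balanced. Conformal measures of a single homeomorphism, to which our currents are analogous, were studied by J. Christensen and K. Thomsen \cite{CT}.

\section{An estimate of the Iwasawa cocycle}\label{cocycle}
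We fix a Cayley graph of $\Gamma$, with distance $d$ and length $|\cdot|$, and use freely the elementary geometry of hyperbolic groups \cite{GH}. A \emph{line of} $y=(a,b)$ is a bi-infinite geodesic oriented from $b$ to $a$. The set $\Omega$ of those $y$ that have a line through $1$ is compact, and its translates cover $\LL$. Multiplying $g$ on either side by a bounded element changes $\mu(g)$ by a bounded amount.

We use the Anosov property in the following form \cite{KLP,BPS}. For every positive root $\alpha$ we have $\alpha(\mu(\gamma))\ge c|\gamma|-C$, with $c>0$. Moreover, if $\gamma_j\in k_je^{\mu(\gamma_j)}K$, with $k_j\in K$, tends to a point of $\partial\Gamma=\Lambda$, then $k_jB$ tends to the same point.

The relation $\sigma(gg',x)=\sigma(g,g'x)+\sigma(g',x)$ gives two identities. For $y=(a,b)$,
\begin{equation}\label{kappa}
\sigma(\gamma,x_w(y))=w^{-1}\sigma(\gamma,a)+\kappa_w(\gamma y)-\kappa_w(y).
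\end{equation}
For $l\in Me^{-H}$, $v\in N$ and $v'=lvl^{-1}$,
\begin{equation}\label{conj}
l\,vwB=v'wB,\qquad\sigma(l,vwB)=-w^{-1}H+\sigma(v',wB)-\sigma(v,wB).
\end{equation}
The first lemma is standard (compare \cite{Q}).

\begin{lem}\label{transv}
Suppose that $\gamma_j\to c\in\Lambda$ and $x_j\to x$, with $x$ transverse to $c$. Then $\gamma_j^{-1}x_j$ accumulates only on $\Lambda$, and $\sigma(\gamma_j^{-1},x_j)-\mu(\gamma_j^{-1})$ has a limit that depends only on $(c,x)$.
\end{lem}
\begin{proof}
Write $\gamma_j=k_je^{H_j}k'_j$ with $H_j=\mu(\gamma_j)$, and pass to a subsequence with $k_j\to k$, so that $kB=c$. By transversality, $k_j^{-1}x_j=v_jw_0B$ with $v_j\to v$ in $N$. We have $e^{-H_j}v_je^{H_j}\to1$. By \eqref{conj}, $\gamma_j^{-1}x_j$ is therefore asymptotic to $(k'_j)^{-1}w_0B$, which accumulates on $\Lambda$ by the Anosov property applied to $\gamma_j^{-1}$. Since $\mu(\gamma_j^{-1})=-w_0H_j$, the same identity gives the limit $-\sigma(v,w_0B)$. This is unchanged if $k$ is replaced by another element of $kM$.
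\end{proof}

For $y=(a,b)$ put $T_y(\gamma)=-\sigma(\gamma^{-1},a)$. Then $T_y(\beta\gamma)=T_y(\beta)+T_{\beta^{-1}y}(\gamma)$, so the maps $T_y:\Gamma\to\Ag$ are uniformly Lipschitz. We fix a distance on $\LL$.

\begin{prop}\label{along}
\begin{enumerate}
\item If $p,q$ lie in this order on a line of $y$, then $T_y(q)-T_y(p)=\mu(p^{-1}q)+O(1)$, uniformly in $y,p,q$.
\item Let $\Omega'\subset\LL$ be compact and $\eps>0$. There is $\theta>0$ such that $|T_y(q)-T_{y'}(q)|\le\eps$ whenever $y,y'$ are $\theta$-close points of $\Omega'$ and so are $q^{-1}y,q^{-1}y'$.
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{kappa} with $w=w_0$,
\begin{equation}\label{flip}
T_y(q)=-w_0\big(\sigma(q^{-1},b)-\kappa_{w_0}(q^{-1}y)+\kappa_{w_0}(y)\big).
\end{equation}

i) We may take $p=1$, so that $y,q^{-1}y\in\Omega$. Suppose that the error tends to infinity along a sequence $(y_j,q_j)$. Then $|q_j|\to\infty$, and after extraction $y_j\to(a,b)$ and $q_j\to a$. Lemma \ref{transv} and \eqref{flip} give $T_{y_j}(q_j)=-w_0\mu(q_j^{-1})+O(1)=\mu(q_j)+O(1)$, a contradiction.

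ii) Otherwise there are sequences such that $y_j,y'_j$ have a common limit $(a,b)$, the points $q_j^{-1}y_j,q_j^{-1}y'_j$ have a common limit, and $|T_{y_j}(q_j)-T_{y'_j}(q_j)|>\eps$. By continuity $|q_j|\to\infty$, and we may assume $q_j\to c\in\Lambda$. If $c\neq a$, Lemma \ref{transv} shows that the difference tends to $0$. If $c\ne b$, the same follows from \eqref{flip}.
\end{proof}

The next lemma says that, seen from a geodesic going to a limit point, any flag approaches a chamber of the apartment of this geodesic.

\begin{lem}\label{rescale}
Let $\ell$ be a line of $y=(a,b)$, let $x\in\cF$ and $w=w(a,x)$. As $p$ tends to $a$ along $\ell$, the distance from $p^{-1}x$ to $x_w(p^{-1}y)$ tends to $0$, and $\sigma(p^{-1},x)+w^{-1}\mu(p)$ stays bounded.
\end{lem}
\begin{proof}
Let $g$ be a frame of $y$. Since $p^{-1}y\in\Omega$, we can choose frames $g_p$ of $p^{-1}y$ in a compact set. Then $p^{-1}g=g_pl_p$ with $l_p\in Me^{-H_p}$. Applying $\sigma(\cdot,B)$ to this equality and using Proposition \ref{along}, we find $H_p=T_y(p)+O(1)=\mu(p)+O(1)$. By the Bruhat decomposition, $x=gvwB$ for some $v\in N$. As $l_pvl_p^{-1}\to1$, both claims follow from \eqref{conj}.
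\end{proof}

The hypothesis (H) controls what happens away from a line.

\begin{lem}\label{away}
Assume {\rm(H)}. Let $\ell_j$ be a line of $y_j$ through $1$, with $y_j\to y$, and let $x_j\to x_w(y)$. Suppose that $|\gamma_j|\to\infty$ and that $1$ is a point of $\ell_j$ nearest to $\gamma_j$. Then $\gamma_j^{-1}x_j$ accumulates only on $\Lambda$, and $\sigma(\gamma_j^{-1},x_j)-\mu(\gamma_j^{-1})$ is bounded.
\end{lem}
\begin{proof}
The Gromov products at $1$ of $\gamma_j$ with the two ends of $\ell_j$ are bounded. Every limit point of $\gamma_j$ is thus different from the two points of $y$, hence transverse to $x_w(y)$. Now apply Lemma \ref{transv}.
\end{proof}

By compactness of $\Omega$, we get in particular the uniform estimate
\begin{equation}\label{off}
P_\psi(\gamma o,x_w(y))\asymp e^{-\psi(\mu(\gamma^{-1}))}
\end{equation}
whenever $1$ is a point nearest to $\gamma$ on some line of $y$.

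\section{Classification of the minimal solutions}
In this section (H) holds and $\psi\in\Psi_s$. A measure $\nu$ on $\cF$ is \emph{$\psi$-conformal} if
$$\int f(\gamma^{-1}x)P_\psi(\gamma o,x)\,d\nu(x)=\int f\,d\nu\qquad(\gamma\in\Gamma,\ f\ge0).$$
The finite $\psi$-conformal measures form a closed cone which is stable under taking minima. The $\psi$-conformal probability measures therefore form a Choquet simplex, possibly empty, whose extreme points are the ergodic ones. We put $\Theta(\psi)=\sum_\gamma e^{-\psi(\mu(\gamma))}$, and we quote two results.

\smallskip
(K) \emph{The minimal solutions of \eqref{eq} on $X$, normalized at $o$, are the functions $P_\psi(\cdot,x)$, $(\psi,x)\in\Psi_s\times\cF$. Every positive solution on $X$ is their integral against a unique finite measure on $\Psi_s\times\cF$.} This is Karpelevich's theorem \cite{Ka}; see also \cite[Chapter XIII]{GJT}.

\smallskip
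(PS) \emph{The set $\Lambda$ carries a $\psi$-conformal probability measure if and only if $\delta_\psi=1$. In that case the measure is unique and $\Theta(\psi)=\infty$.} See \cite{Sa,CZZ}. In particular, $\Theta(\psi)<\infty$ if and only if $\delta_\psi<1$.

\smallskip
We shall twice use the following remark. Suppose that $x$ is transverse to $c\in\Lambda$ and that $\sum P_\psi(\gamma o,x)$, taken over the $\gamma$ in a neighbourhood of $c$, is finite. Then $\Theta(\psi)<\infty$. Indeed, the terms are comparable to $e^{-\psi(\mu(\gamma^{-1}))}$ on a smaller neighbourhood by Lemma \ref{transv}, and finitely many translates of that neighbourhood cover all but finitely many elements of $\Gamma$.

\begin{prop}\label{orbit}
Let $x\in\cF$, and let $Z(x)$ be the set of points of $\Lambda$ not transverse to $x$.
\begin{enumerate}
\item The set $Z(x)$ is finite.
\item If $|\gamma_j|\to\infty$, then $\gamma_j^{-1}x$ accumulates only on $\cA$.
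\item The series $\sum_\gamma P_\psi(\gamma o,x)$ converges if and only if $\Theta(\psi)<\infty$ and \eqref{ray} holds for all $a\in Z(x)$.
\end{enumerate}
\end{prop}
\begin{proof}
Given $a\in\Lambda$, choose $b\in\Lambda\setminus\{a\}$ and a line $\ell$ of $y=(a,b)$, and write $w=w(a,x)$.

i) Suppose that points $a_j\in Z(x)\setminus\{a\}$ tend to $a$. Take $p_j\in\ell$ at bounded distance from the centre of the ideal triangle $(a,b,a_j)$. Then $p_j\to a$, and after extraction $p_j^{-1}(a,b,a_j)$ tends to a triple $(a',b',c')$ of distinct points. By Lemma \ref{rescale}, $p_j^{-1}x\to x_w(a',b')$. Since transversality is an open condition, $c'$ is not transverse to $x_w(a',b')$. This contradicts (H). Hence $Z(x)$ has no accumulation point.

ii) We may assume $\gamma_j\to a$. Write $\gamma_j=p_j\beta_j$, where $p_j$ is a point of $\ell$ nearest to $\gamma_j$. Then $p_j\to a$, and after extraction $p_j^{-1}y\to y'$ and $p_j^{-1}x\to x_w(y')$. If $\beta_j=\beta$ along a subsequence, then $\gamma_j^{-1}x\to x_w(\beta^{-1}y')$ along it. If $|\beta_j|\to\infty$, Lemma \ref{away} shows that the limit points lie in $\Lambda=\cF_1$.

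iii) Lemmas \ref{rescale} and \ref{away}, applied to sequences as in ii), give a half-line $\ell_a\subset\ell$ ending at $a$ such that
$$P_\psi(p\beta o,x)\asymp e^{(w\psi)(\mu(p))}\,e^{-\psi(\mu(\beta^{-1}))}$$
whenever $p\in\ell_a$ is a point of $\ell$ nearest to $p\beta$. These elements $p\beta$ include all elements of $\Gamma$ in a neighbourhood of $a$. Up to constants, their contribution to the series lies between $S_a$ and $\Theta(\psi)S_a$, where
$$S_a=\sum_{p\in\ell_a}e^{(w\psi)(\mu(p))}.$$
The finiteness of $S_a$ is equivalent to \eqref{ray}. It is automatic for $a\notin Z(x)$, because $(w_0\psi)(\mu(p))=-\psi(\mu(p^{-1}))\le C-c|p|$. By compactness of $\Lambda$, the stated conditions are sufficient, and \eqref{ray} is necessary. The necessity of $\Theta(\psi)<\infty$ follows from i) and the remark above.
\end{proof}

We now turn to the sets $\cF_w$.

\begin{prop}\label{mass}
Let $w\ne1,w_0$.
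\begin{enumerate}
\item We have $\cF_w=\cF_{w_0w}$, and this set is disjoint from the other $\cF_{w'}$, in particular from $\Lambda$. The set $\cF_w\cup\Lambda$ is compact, and $x_w:\LL\to\cF_w$ is a homeomorphism.
\item The map $m\mapsto\nu=(x_w)_*(e^{-\psi\circ\kappa_w}m)$ is a bijection from the $w\psi$-currents onto the nonzero $\psi$-conformal Radon measures on $\cF_w$. Such a measure $\nu$ is finite if and only if $\Theta(\psi)<\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
i) We have $x_w(b,a)=x_{w_0w}(a,b)$, and $Z(x_w(a,b))=\{a,b\}$ by (H), whereas $Z(a)=\{a\}$. This gives the first sentence and the injectivity of $x_w$.

Suppose that $y_j$ leaves every compact subset of $\LL$, and let $p_j$ be a point nearest to $1$ on a line of $y_j$. Apply Lemma \ref{away} to convergent subsequences of $p_j^{-1}y_j$, with $\gamma_j=p_j^{-1}$. It shows that $x_w(y_j)$ accumulates only on $\Lambda$. Hence $\cF_w\cup\Lambda$ is compact and $x_w:\LL\to\cF_w$ is proper.

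ii) The bijection is a restatement of \eqref{kappa}. We view $\nu$ as a measure on $\LL$. Let $D(y)$ be the union of the lines of $y$, and $\pi(y)$ the set of points of $D(y)$ nearest to $1$. By hyperbolicity, $1\le\#\pi(y)\le C$. For $y\in\Omega$, let $V(y)$ be the set of $\gamma$ for which $1$ is a nearest point of $D(y)$. Conformality gives
$$\int\#\pi(y)\,d\nu(y)=\sum_{\gamma}\nu\{y:\gamma^{-1}\in\pi(y)\}=\int_\Omega\sum_{\gamma\in V(y)}P_\psi(\gamma o,x_w(y))\,d\nu(y).$$
By \eqref{off}, this is at most $C\,\Theta(\psi)\,\nu(\Omega)$.

Conversely, suppose that $\nu$ is finite. The inner sum is then finite almost everywhere on $\Omega$. By quasi-invariance there is a $y$ such that, for every $p\in D(y)$, the sum of $P_\psi(\gamma o,x_w(y))$ over the $\gamma$ having $p$ as a nearest point is finite. Take $c\in\Lambda$ different from the two points of $y$. The elements of a small neighbourhood of $c$ have only finitely many nearest points altogether. The remark above gives $\Theta(\psi)<\infty$.
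\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
We have $P_\psi(\gamma z,x)=P_\psi(\gamma o,x)P_\psi(z,\gamma^{-1}x)$. By the uniqueness in (K), a positive solution on $X$ is $\Gamma$-invariant exactly when its measure on $\Psi_s\times\cF$ is an integral over $\psi$ of $\psi$-conformal measures. The minimal solutions on $\Gamma\backslash X$ are thus the functions $\int P_\psi(\cdot,x)\,d\nu(x)$, where $\psi\in\Psi_s$ and $\nu$ is a nonzero finite ergodic $\psi$-conformal measure.

Such a measure is carried by $\Lambda$, by one of the sets $\cF_w$ with $w\ne1,w_0$, or by $\cF\setminus\cA$. The first case gives family i), by (PS). The second gives family iii), by Proposition \ref{mass}.

By Proposition \ref{orbit} ii), a point outside $\cA$ is isolated in its orbit, and its stabilizer is finite, hence trivial. As $U$ runs over a countable basis of open sets, the Borel sets $U\setminus\bigcup_{\gamma\ne1}\gamma U$ therefore cover $\cF\setminus\cA$. Each of them meets every orbit at most once, so an ergodic measure that charges one of them has an atom $x$. It is then a multiple of
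$$\sum_\gamma P_\psi(\gamma o,x)\,\delta_{\gamma^{-1}x}.$$
Conversely, this measure is conformal and ergodic. Proposition \ref{orbit} iii) says when it is finite, and we obtain family ii).
\end{proof}

\section{Approximation of currents}\label{currents}
Fix $\varphi\in\Ag^*$. We call $h_y=\varphi\circ T_y$ the \emph{height} and $t_y=\rho\circ T_y$ the \emph{time}. By Proposition \ref{along}, the time is an orientation preserving quasi-isometry from each line of $y$ to $\R$, with uniform constants. A $\varphi$-current is characterized by
\begin{equation}\label{cur}
\int f(\gamma^{-1}y)e^{h_y(\gamma)}\,dm(y)=\int f\,dm.
\end{equation}

We first describe the gluing. For all $g,g'\in\Gamma$ we can choose a connector $c(g,g')\in\Gamma$ of uniformly bounded length such that $|g\,c(g,g')\,g'|\ge|g|+|g'|$ \cite[Lemma 2.4]{Go}. Call \emph{letter} an element of length at least $L_0$, where $L_0$ is a large constant. Given a sequence of letters $(g_k)_{k\in\mathbb Z}$, put $p_0=1$ and $p_{k+1}=p_kg_k\,c(g_k,g_{k+1})$. By the local-to-global principle, the broken line through the points $p_k$ and $p_kg_k$ is a quasi-geodesic with uniform constants. Let $y$ be its pair of ends. By the Morse lemma and Proposition \ref{along},
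\begin{equation}\label{glue}
T_y(q)-T_y(p)=\mu(p^{-1}q)+O(1)
\end{equation}
for all $p,q$ in this order on the broken line.

In particular, gluing $k$ copies of $g$ and $k'$ copies of $g'$ gives an element with Cartan projection $k\mu(g)+k'\mu(g')+O(k+k')$. This has two consequences. The cone $\cL$ is convex. Also, if $\varphi\ge0$ on $\cL$, then $\varphi\circ\mu$ is bounded below on $\Gamma$.

If $\varphi$ takes both signs on $\cL$, then $\varphi\circ\mu$ is unbounded in both directions. In that case we fix two letters $g_+$ and $g_-$ such that, in any broken line, $h_y(p_{k+1})-h_y(p_k)$ is at least $1$ when $g_k=g_+$, and at most $-1$ when $g_k=g_-$.

Next we cut a current into pieces. Let $f:\LL\to\R^d$ be continuous with compact support. Choose $f_0\in C_c(\LL)$ with $f_0\ge|f|$ and $f_0\ge1$ on $\Omega$. Fix $R$ such that, if $f_0(\gamma^{-1}y)>0$, then $\gamma$ is within distance $R$ of every line and every broken line with ends $y$. Until the end of the proof of Proposition \ref{dense}, constants may depend on $f_0$.

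A \emph{piece} is a pair $(y,J)$, where $J=[1,g]$ is a positively oriented segment of a line of $y$. For such a pair we put
$$S(f)=\sum_{d(\gamma,J)\le R}f(\gamma^{-1}y)\,e^{h_y(\gamma)}.$$
The \emph{mean} of the piece is $S(f)/S(f_0)$. The piece is \emph{$\eta$-thin} if $1+e^{h_y(g)}\le\eta\,S(f_0)$, that is, if its ends carry little weight. Since $h_y$ is Lipschitz, $\sum_{d(\gamma,J)\le R}e^{h_y(\gamma)}\asymp S(f_0)$, and $\eta$-thin pieces are long when $\eta$ is small.

\begin{lem}\label{cut}
Let $m$ be a $\varphi$-current and $\eta>0$. Then $m(f)/m(f_0)$ is within $\eta$ of a convex combination of the means of finitely many $\eta$-thin pieces.
\end{lem}
\begin{proof}
Let $\Gamma$ act on $\LL\times\R$ by $\gamma^{-1}(y,r)=(\gamma^{-1}y,r+t_y(\gamma))$. For a function $\phi$ on this space, put
$$\Sigma\phi(y,r)=\sum_\gamma\phi(\gamma^{-1}(y,r))\,e^{h_y(\gamma)}.$$
Then $\Sigma\phi(\gamma^{-1}(y,r))=e^{-h_y(\gamma)}\Sigma\phi(y,r)$. Let $L$ be large and $\chi(y,r)=f_0(y)\mathbf 1_{[0,L]}(r)$. If $|\phi|\le\chi$, a termwise application of \eqref{cur} gives
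$$\int\frac{\Sigma\phi}{\Sigma\chi}\,\chi\,dm\,dr
=\int\phi\,\sum_\gamma\frac{\chi(\gamma(y,r))\,e^{h_y(\gamma^{-1})}}{\Sigma\chi(y,r)}\,dm\,dr=\int\phi\,dm\,dr.$$
Let $\Pi$ be the probability measure proportional to $\chi\,dm\,dr$. Take $\phi_1=f\,\mathbf 1_{[0,L]}$ and $\phi_2=\chi\,\mathbf 1_{\{r\notin(C_1,L-C_1)\}}$, where $C_1$ is a Lipschitz constant for the $t_y$. The $\Pi$-average of $\Sigma\phi_1/\Sigma\chi$ is $m(f)/m(f_0)$, and that of $\Sigma\phi_2/\Sigma\chi$ is $2C_1/L$. The second ratio is thus at most $L^{-1/2}$ outside a set of $\Pi$-measure $O(L^{-1/2})$.

Take $(y,r)$ outside that set, and a line of $y$. Let $p$ and $q$ be the first and last vertices of the line at which $r+t_y\in[0,L]$. Both contribute to $\Sigma\phi_2$, so
$$e^{h_y(p)}+e^{h_y(q)}\le L^{-1/2}\,\Sigma\chi(y,r).$$
Among the $\gamma$ with $f_0(\gamma^{-1}y)>0$, the conditions $r+t_y(\gamma)\in[0,L]$ and $d(\gamma,[p,q])\le R$ are equivalent, except at bounded distance from $p$ or $q$. Hence the piece $(p^{-1}y,p^{-1}[p,q])$ is $O(L^{-1/2})$-thin, and its mean is $\Sigma\phi_1/\Sigma\chi+O(L^{-1/2})$. Averaging with respect to $\Pi$ and taking $L$ large proves the lemma.
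\end{proof}

\begin{prop}\label{dense}
Suppose that $\varphi$ takes both signs on $\cL$, or vanishes identically on $\cL$. Then the $\varphi$-currents carried by a single $\Gamma$-orbit are vaguely dense among all $\varphi$-currents, and infinitely many orbits carry one.
\end{prop}
\begin{proof}
In the first case, consider sequences of letters equal to $g_+$ near $-\infty$ and to $g_-$ near $+\infty$. The height decreases linearly at both ends, so
$$m_y=\sum_{\gamma\in\Gamma}e^{h_y(\gamma)}\delta_{\gamma^{-1}y}$$
is a Radon measure, and it satisfies \eqref{cur}. Using runs of $g_-$ and $g_+$, we can produce two peaks arbitrarily far apart, whose heights are within a fixed constant of the maximum. A given $y$ allows only a bounded distance between such peaks, so infinitely many orbits occur.

In the second case $\varphi\circ\mu$ is bounded, and we consider periodic sequences of letters. More generally, let $y$ be the pair of fixed points of any $\beta\ne1$. Then $h_y(\beta^k)=kh_y(\beta)$ is bounded, so $h_y(\beta)=0$. The same sum, taken over $\langle\beta\rangle\backslash\Gamma$, defines a current $m_y$. Again there are infinitely many orbits.

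Let $m$ be a $\varphi$-current and $\eps>0$. It remains to find $y$ as above with
\begin{equation}\label{goal}
m_y(f)/m_y(f_0)=m(f)/m(f_0)+O(\eps).
\end{equation}
Let $\eta\le\eps$, to be chosen in terms of $\eps$. Lemma \ref{cut} gives $\eta$-thin pieces $(y_i,J_i)$, with $J_i=[1,\beta_i]$, sums $S_i$ and means $\bar f_i$, and a convex combination $\sum c_i\bar f_i$ within $\eta$ of $m(f)/m(f_0)$. For small $\eta$ the $\beta_i$ are letters. Let $q_i$ be a middle vertex of $J_i$.

\smallskip
\emph{Contribution of one piece.} Suppose that $\beta_i$ occurs in a broken line with ends $y$, starting at the vertex $p$. Define the \emph{weight} of this occurrence by
$$\omega=e^{h_y(pq_i)-h_{y_i}(q_i)}\,S_i(f_0).$$
By \eqref{glue}, for $d(\gamma,J_i)\le R$ we have
\begin{equation}\label{compare}
e^{h_y(p\gamma)}\asymp\omega\,e^{h_{y_i}(\gamma)}/S_i(f_0),
\end{equation}
with constants independent of $\eps$ and $\eta$. In particular $e^{h_y}=O(\eta\omega)$ at both ends of $pJ_i$.

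The lines of $p^{-1}y$ and of $y_i$ follow $J_i$ at bounded distance. Thus $(p\gamma)^{-1}y$ and $\gamma^{-1}y_i$ lie in a fixed compact set, and they are as close as we wish when $\gamma$ is far enough from the ends of $J_i$. Apply Proposition \ref{along} ii) between $q_i$ and $\gamma$. We find $R_\eps$ such that, if $\gamma$ and $q_i$ are at distance at least $R_\eps$ from these ends, the ratio of the two sides of \eqref{compare} lies in $[e^{-\eps},e^\eps]$. We may also require that the values of $f$, and those of $f_0$, at the two points differ by at most $\eps$.

Now fix $\eta$ so small that each $q_i$ is that far from the ends, and that the $R_\eps$-neighbourhoods of the ends contribute $O(\eps\omega)$. Then
\begin{equation}\label{one}
\sum_{d(\gamma,pJ_i)\le R}(f,f_0)(\gamma^{-1}y)\,e^{h_y(\gamma)}=\omega\,\big((\bar f_i,1)+O(\eps)\big).
\end{equation}

\smallskip
\emph{Balancing the weights.} We build a finite word from left to right, beginning with $\beta_1$. From here on, all weights and all values of $e^{h_y}$ are divided by the weight of this first occurrence. Proposition \ref{along} ii), applied between the middle vertices of two occurrences, has the following consequence. Once an occurrence of $\beta_i$ has been written, its weight is known up to a factor $e^{\pm\eps}$, however the word is later completed on either side. We record its value for one arbitrary completion.

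Suppose that the word ends with a piece and that we wish to append $\beta_i$. If $\varphi$ vanishes on $\cL$, we append it directly. Heights are bounded, so its weight lies between two positive constants that depend only on the finite family of pieces.

If $\varphi$ takes both signs, we first insert a run of letters $g_+$, or a run of letters $g_-$. By \eqref{glue}, the height at the end of a word, measured from its start, is determined up to $O(1)$ by that word. It moves by bounded steps towards $+\infty$ or $-\infty$ as the run grows. We can therefore choose the run so that the weight of the new occurrence lies in $[1/C,C]$, with $C$ independent of $\eps$ and $\eta$. At both ends of the run, $e^{h_y}=O(\eta)$ by \eqref{compare}. Along the run the heights $h_y(p_k)$ are monotone with steps at least $1$. The $R$-neighbourhood of the run thus contributes only $O(\eta)$.

Let $Q$ be large. We append $\beta_1$ repeatedly until its recorded weights add up to at least $c_1Q$. We then do the same with $\beta_2$ and $c_2Q$, and so on. Finally we complete the word: in the first case by $g_+$ on the left and $g_-$ on the right, which adds $O(\eta)$, and in the second case periodically.

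The neighbourhoods of distinct letters overlap only at bounded distance from their ends, and the connectors also lie there. Summing \eqref{one} over the occurrences, we obtain
$$\big(m_y(f),m_y(f_0)\big)=Q\Big(\big(\textstyle\sum_ic_i\bar f_i,\,1\big)+O(\eps)+o(1)\Big)\qquad(Q\to\infty),$$
up to our normalizing factor. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poulsen}]
Take $\varphi=w\psi$. Let $\mathcal C$ be the simplex of $\psi$-conformal probability measures on the compact set $\cF_w\cup\Lambda$. By (PS) these measures give no mass to $\Lambda$. By Proposition \ref{mass}, they correspond to the $\varphi$-currents up to scale.

i) Suppose that $\varphi$ does not vanish on $\cL\setminus\{0\}$. By convexity it has a constant sign there, so $\pm\varphi(\mu(\gamma))\ge c|\gamma|-C$ for one choice of sign. Every piece then satisfies $S(f_0)\le C'(1+e^{h_y(g)})$. By Lemma \ref{cut}, there is no $\varphi$-current.

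Suppose now that $\varphi$ vanishes at a nonzero point of $\cL$. We claim that $h_y$ is bounded above along some line $\ell$ of some $y$. If $\varphi$ takes both signs, use the sequence $\cdots g_+g_+g_-g_-\cdots$. Otherwise we may treat the case $\varphi\ge0$ on $\cL$, since the line we construct has bounded height. Then $\varphi\circ\mu$ is bounded below, and there are $\gamma_j\to\infty$ with $\varphi(\mu(\gamma_j))=o(|\gamma_j|)$. Cut $[1,\gamma_j]$ into segments of length $k$ and use \eqref{glue}. For large $j$, one of these segments $[p,q]$ has $\varphi(\mu(p^{-1}q))\le C$, with $C$ independent of $k$. The lower bound on $\varphi\circ\mu$ then bounds $|\varphi\circ\mu|$ on all its subsegments. Centring these segments at $1$ and letting $k\to\infty$, we get the line.

We may assume that $1\in\ell$. Put $x=x_w(y)$. By \eqref{kappa}, $P_\psi(po,x)$ is bounded for $p\in\ell$. A point $p\in\ell$ nearest to $\gamma$ satisfies $|p|\le2|\gamma|$. By \eqref{off} and $\Theta(\psi)<\infty$, the measures
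$$\nu_\eps=\sum_\gamma e^{-\eps|\gamma|}P_\psi(\gamma o,x)\,\delta_{\gamma^{-1}x}\qquad(\eps>0)$$
are therefore finite. They satisfy the conformality relation for $\beta\in\Gamma$ up to a factor $e^{\pm\eps|\beta|}$. As in Patterson's construction \cite{Pa}, any weak limit of their normalizations as $\eps\to0$ belongs to $\mathcal C$.

ii) The hypothesis is that of Proposition \ref{dense}, so $\mathcal C$ has more than one point. Let $\nu\in\mathcal C$. There are ergodic $\nu_j\in\mathcal C$ and scalars $r_j>0$ such that $r_j\nu_j\to\nu$ vaguely on $\cF_w$. After extraction, $\nu_j\to\nu'$ in $\mathcal C$. Since $\cF_w$ is open in $\cF_w\cup\Lambda$, this convergence is also vague on $\cF_w$. Thus $\nu'$ is proportional to $\nu$, hence equal to it. So $\mathcal C$ is the Poulsen simplex.

The map $\nu\mapsto\int P_\psi(\cdot,x)\,d\nu(x)$ is affine and continuous, and it is injective by (K). It is a homeomorphism of $\mathcal C$ onto its image, and it sends the extreme points to the normalized functions of type iii).
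\end{proof}

\section{Applications}\label{appl}
The hypothesis (H) holds for every Anosov subgroup of a product of rank one groups, because each coordinate of $x_w(a,b)$ is the corresponding coordinate of $a$ or of $b$. It is also stable under small deformations, since $\Gamma$ acts cocompactly on distinct triples and the limit map varies continuously \cite{GW}.

Let now $\Gamma\subset\PSL_n(\R)$, $n\ge3$, be the image of a Hitchin representation of a closed surface group. We use three known facts.
\begin{itemize}
\item The group $\Gamma$ is Anosov \cite{La}.
\item Its limit set is positive \cite{FG}. For distinct $a,b,c\in\Lambda$ there is a basis in which $a$ and $b$ are the ascending and descending coordinate flags and $c=vb$, where $v$ is unipotent upper triangular and all its minors that are not forced to vanish are positive.
\item Every simple root $\alpha_i$ has critical exponent $\delta_{\alpha_i}=1$ \cite{PS,PSW}.
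\end{itemize}
The Pl\"ucker coordinates of the subspaces of $c$ are the minors of $v$ on its last columns, and none of these is forced to vanish. So $c$ is transverse to all coordinate flags, which is (H). Moreover every $\psi\in\Psi_s$ satisfies $\psi\ge\rho\ge2\min_i\alpha_i$ on $\bar\Ag^+$, whence $\delta_\psi\le1/2$.

\begin{thm}\label{hitchin}
Let $\Gamma\subset\PSL_n(\R)$ be a Hitchin group, and consider harmonic functions on $\Gamma\backslash X$.
\begin{enumerate}
\item If $n\ge4$, the minimal Martin boundary contains a copy of $\ell^2$.
\item The same holds if $n=3$ and the sector $\cL$ has angle greater than $\pi/6$.
\item If $n=3$ and this angle is less than $\pi/6$, the minimal harmonic functions are the multiples of the series $\sum_\gamma P_\psi(\gamma z,x)$, where $\psi\in\Psi_{|\rho|}$ and the flag $x$ shares neither its point nor its line with a flag of $\Lambda$.
\end{enumerate}
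\end{thm}
\begin{proof}
We identify $\Ag$ and $\Ag^*$ with the vectors of sum zero in Euclidean $\R^n$. Thus $\rho_i=\frac{n+1}2-i$ and $|\rho|^2=n(n^2-1)/12$.

i) There is a nonzero $H\in\cL$ at which $\alpha_1$ is the smallest simple root. Otherwise, for some $\eps>0$, we would have $\alpha_1(\mu(\gamma))\ge(1+\eps)\min_i\alpha_i(\mu(\gamma))$ for all but finitely many $\gamma$, and this would give $\delta_{\alpha_1}<1$.

Write $H=(H_1,\dots,H_n)$, and let $\tau=H_1-H_2>0$ be its smallest gap. Since $nH_2=\sum_k(H_2-H_k)$ and $n\ge4$,
\begin{equation}\label{gaps}
nH_2\ge H_2-H_n\ge\max(H_3-H_n,\,2\tau).
\end{equation}
Consider the rearrangements $H'$ of $H$ with first entry $H_1$ and last entry $H_2$. When the other entries are in decreasing order, $\langle\rho,H'\rangle>0$. When they are in increasing order, their gaps are at least $\tau$, so
$$\langle\rho,H'\rangle\le\tau\,\frac{n-1}2-\tau\sum_{i=2}^{n-1}\rho_i^2=\tau\,\frac{n-1}{2}\Big(1-\frac{(n-2)(n-3)}6\Big)\le\tau\le\frac{nH_2}2.$$
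Exchanging two adjacent middle entries changes $\langle\rho,H'\rangle$ by at most $nH_2$, by \eqref{gaps}. One of these rearrangements, say $H'=w^{-1}H$, therefore satisfies $|\langle\rho,H'\rangle|\le nH_2/2$.

The fundamental weights $\varpi_1$ and $\varpi_{n-1}$ have norm less than $1$, and they take the values $H_1$ and $-H_2$ on $H'$. Since $|\rho|>n/2$ and $H_1>H_2>0$, the two elements
$$\psi_+=\rho+|\rho|\frac{\varpi_1}{|\varpi_1|},\qquad\psi_-=\rho+|\rho|\frac{\varpi_{n-1}}{|\varpi_{n-1}|}$$
of $\Psi_{|\rho|}$ satisfy $(w\psi_+)(H)>0>(w\psi_-)(H)$. In particular $w\neq1,w_0$. These inequalities persist when $H$ is moved slightly into the relative interior of $\cL$. As $\Psi_{|\rho|}$ is connected, some $w\psi$ vanishes at that point, and Theorem \ref{poulsen} applies.

ii), iii) Measure angles from $\rho$. The Weyl chamber is the sector $[-\frac\pi6,\frac\pi6]$. The cone $\cL$ is a sector $[-\theta,\theta]$, because it is convex and invariant under $-w_0$. The direction of $\rho+\lambda$ bisects those of $\rho$ and $\lambda$, so the directions of $\Psi_{|\rho|}$ fill $[-\frac\pi{12},\frac\pi{12}]$. Up to sign, the directions of $w\psi$ then fill $[\frac\pi4,\frac{5\pi}{12}]$ if $w$ has length $1$, and $[\frac{7\pi}{12},\frac{3\pi}4]$ if $w$ has length $2$.

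If $\theta>\frac\pi{12}$, some $w\psi$ vanishes inside $\cL$, and Theorem \ref{poulsen} gives ii). If $\theta<\frac\pi{12}$, then $w\psi$ is positive on $\cL\setminus\{0\}$ when $w$ has length at most $1$, and negative otherwise. Family iii) of Theorem \ref{class} is then empty. Condition \eqref{ray} says that no $w(a,x)$ has length at most $1$, which is the stated condition on $x$. It excludes $\cA$, since one of $w$ and $w_0w$ always has length at most $1$.
\end{proof}

\begin{rem}
\begin{enumerate}
\item The phenomenon already appears in dimension $4$. Let a cocompact Fuchsian surface group act diagonally on the bidisc, and let $P$ be the Poisson kernel of the disc. For $\psi=2\rho$, the functions of type iii) are
$$u(z_1,z_2)=\int P(z_1,a)\,P(z_2,b)\,|a-b|^2\,dm(a,b),$$
where $m$ is an ergodic oriented geodesic current. Each ergodic invariant measure of the geodesic flow of the surface thus gives its own minimal harmonic function.

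\item The results of Section \ref{currents} on currents, up to Proposition \ref{dense}, hold for every non-elementary torsion-free group that is Anosov with respect to $B$. The classification uses (H) in an essential way, and we do not claim it without this hypothesis. We also do not determine all the non-minimal points of the Martin boundary. Since that boundary is closed, it contains the whole Poulsen simplex of Theorem \ref{poulsen}.
\end{enumerate}
\end{rem}

\begin{thebibliography}{PSW}
\bibitem[BPS]{BPS} J. Bochi, R. Potrie, A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).
\bibitem[Bo]{Bo} F. Bonahon, \emph{Geodesic currents on negatively curved groups}, in Arboreal group theory, MSRI Publ. 19, Springer, 1991.
\bibitem[CZZ]{CZZ} R. Canary, T. Zhang, A. Zimmer, \emph{Patterson--Sullivan measures for transverse subgroups}, J. Mod. Dyn. 20 (2024).
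\bibitem[CT]{CT} J. Christensen, K. Thomsen, \emph{KMS states on the crossed product $C^*$-algebra of a homeomorphism}, Ergodic Theory Dynam. Systems 42 (2022).
\bibitem[EO]{EO} S. Edwards, H. Oh, \emph{Temperedness of $L^2(\Gamma\backslash G)$ and positive eigenfunctions in higher rank}, Comm. Amer. Math. Soc. 3 (2023).
\bibitem[FG]{FG} V. Fock, A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).
\bibitem[GH]{GH} \'E. Ghys, P. de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Progr. Math. 83, Birkh\"auser, 1990.
\bibitem[Go]{Go} S. Gou\"ezel, \emph{Local limit theorem for symmetric random walks in Gromov-hyperbolic groups}, J. Amer. Math. Soc. 27 (2014).
\bibitem[GW]{GW} O. Guichard, A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).
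\bibitem[GJT]{GJT} Y. Guivarc'h, L. Ji, J. C. Taylor, \emph{Compactifications of symmetric spaces}, Progr. Math. 156, Birkh\"auser, 1998.
\bibitem[JM]{JM} L. Ji, R. MacPherson, \emph{Geometry of compactifications of locally symmetric spaces}, Ann. Inst. Fourier 52 (2002).
\bibitem[KL]{KL} M. Kapovich, B. Leeb, \emph{Finsler bordifications of symmetric and certain locally symmetric spaces}, Geom. Topol. 22 (2018).
\bibitem[KLP]{KLP} M. Kapovich, B. Leeb, J. Porti, \emph{Anosov subgroups: dynamical and geometric characterizations}, Eur. J. Math. 3 (2017).
\bibitem[Ka]{Ka} F. I. Karpelevich, \emph{The geometry of geodesics and the eigenfunctions of the Beltrami--Laplace operator on symmetric spaces}, Trans. Moscow Math. Soc. 14 (1965).
\bibitem[La]{La} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).
\bibitem[LO]{LO} M. Lee, H. Oh, \emph{Dichotomy and measures on limit sets of Anosov groups}, Int. Math. Res. Not. (2024).
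\bibitem[LOS]{LOS} J. Lindenstrauss, G. Olsen, Y. Sternfeld, \emph{The Poulsen simplex}, Ann. Inst. Fourier 28 (1978).
\bibitem[Pa]{Pa} S. J. Patterson, \emph{The limit set of a Fuchsian group}, Acta Math. 136 (1976).
\bibitem[PoS]{PS} R. Potrie, A. Sambarino, \emph{Eigenvalues and entropy of a Hitchin representation}, Invent. Math. 209 (2017).
\bibitem[PSW]{PSW} M. B. Pozzetti, A. Sambarino, A. Wienhard, \emph{Conformality for a robust class of non-conformal attractors}, J. Reine Angew. Math. 774 (2021).
\bibitem[Q]{Q} J.-F. Quint, \emph{Mesures de Patterson--Sullivan en rang sup\'erieur}, Geom. Funct. Anal. 12 (2002).
\bibitem[Sa]{Sa} A. Sambarino, \emph{A report on an ergodic dichotomy}, Ergodic Theory Dynam. Systems 44 (2024).
\bibitem[Si]{Si} K. Sigmund, \emph{On the space of invariant measures for hyperbolic flows}, Amer. J. Math. 94 (1972).
\bibitem[Su]{Su} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987).
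\end{thebibliography}

\end{document}
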